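# Minimax Estimation and Support Recovery in High-Dimensional Singular Index Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rates in singular models are usually derived one model at a time, from a two-point modulus that need not give the right answer when the dimension grows. We determine the minimax exponent in all analytic Gaussian index models, for every bounded rotation-invariant pseudometric loss, when $d=n^{\alpha+o(1)}$ with $0<\alpha<1$. Neither identifiability nor nonsingular information is assumed. Up to a factor $n^{o(1)}$ in the sample size, the minimax risk is given by an explicit finite-dimensional modulus built from Hermite coefficients. For subanalytic classes and losses, the risk is $n^{-r(\alpha)+o(1)}$, where $r$ is continuous and piecewise affine with finitely many rational pieces. The lower bound rests on a general information inequality for mixtures of product measures. In the Gaussian/probit selection model, one slope has rate $n^{-1/3}$ despite $d$ dense confounders. The size of a $d$-dimensional slope has rate $n^{-1/3}+d^{1/4}n^{-1/2}$, and the slopes of $d$ outcomes have rate $n^{-1/3}+(d/n)^{3/8}$.

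**Keywords:** Singular information, minimax rates, multi-index models, sample selection, support recovery.

## 1. Introduction

When Fisher information degenerates, the attainable accuracy depends on how far a target can move while the observed law barely changes. Song (2026) carried out this calculation for the Gaussian/probit selection model with a fixed number of covariates, and found worst-case slope error $n^{-1/3}$. We ask for a rule that covers general singular models and remains valid when the dimension grows.

Evaluating a two-point modulus at $(d/n)^{1/2}$ instead of $n^{-1/2}$ does not give the answer. Some directions are learned accurately, and features along them are resolved to $n^{-1/2}$. Others are never found. Still others are learned with a small correlation, which may expose further directions through interactions. A singular model can mix all these scales, and the hardest alternatives are then two different high-dimensional mixtures.

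We show that a finite-dimensional modulus accounts for all of these effects (Theorem 3.1). Its lower bound comes from an inequality that controls the information in a mixture by a one-observation quantity. Its upper bound comes from a pilot subspace and finitely many tree contractions of empirical Hermite tensors. It follows that every subanalytic problem in the class has a phase diagram with finitely many regimes (Theorem 3.2).

**Related work.** Singular selection likelihoods go back to Lee and Chesher (1986); see also Rotnitzky et al. (2000). Moduli as a route to minimax rates are due to Donoho and Liu (1991). Recent general results include exact constants with a scalar unidentified coordinate (Yang and Wu, 2026, who also treat one sparse extension) and weak-signal sample complexity in fixed dimension (Balanov, Bendory and Edidin, 2026).

In growing dimension, sharp rates are known for particular models, including location mixtures (Doss et al., 2023) and detection in regression (Ingster, Tsybakov and Verzelen, 2010). Higher-order estimators based on sample splitting treat smooth functionals (Robins et al., 2008; Koltchinskii and Li, 2023). Here the model is general and the target need not be smooth in the law.

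Several of our tools have antecedents. Tree polynomials appear in Montanari and Wein (2022). Skeja et al. (2026) bound low-degree tests between two planted laws, whereas our lower bound concerns all procedures. Conditioning on extra observations is related to pinning (Montanari, 2008), and the overlap recursion is a form of the cavity method. Noetherian arguments are used by Watanabe (2009), Belkin and Sinha (2010) and Cârstea (2026). Our alignment step uses a standard Procrustes calculation (Ge, Jin and Zheng, 2017).

Section 2 defines the experiment and Section 3 states the characterization. Section 4 gives the two matching constructions, and Section 5 treats sample selection. All proofs are in Appendices A–F.

## 2. The index experiment and the parameter class

Fix $k\ge1$, a $\sigma$-finite space $(\mathcal Y,\mu)$ and a compact set $\Theta$ in a Euclidean space. Let $\nu_d=N(0,I_d)$, and let $\mathrm{St}(d,k)$ denote the $d\times k$ matrices with orthonormal columns. For $\theta\in\Theta$, let $q_\theta(z,y)>0$ be a probability density relative to $\nu_k\otimes\mu$, continuously differentiable in $z$. We observe $n$ independent draws from
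$$P_{\theta,U}(dx,dy)=q_\theta(U^Tx,y)\,\nu_d(dx)\,\mu(dy),\qquad U\in\mathrm{St}(d,k).$$
This includes regressions with Gaussian design, and latent-variable models in which $Y$ is absent.

A *configuration* is a triple $\xi=(\theta,C,S)$ with $C,S\in\mathbb R^{k\times k}$ and $C^TC+S^TS=I$. It represents $U=VC+HS$, where $V,H\in\mathrm{St}(d,k)$ and $V^TH=0$. We call $w=V^Tx$ visible and $z=H^Tx$ hidden. With $h_a$, $a\in\mathbb N^k$, the orthonormal Hermite polynomials, put
$$q_\xi(w,z,y)=q_\theta(C^Tw+S^Tz,y),\qquad c_a(\xi)=\int q_\xi\,h_a(z)\,\nu_k(dz),\qquad p_\xi=c_0(\xi).$$
Thus $p_\xi$ is the density of $(w,y)$. Norms $\|\cdot\|_1$ refer to the Gaussian measures and $\mu$. Call $\xi$ *flat* if $q_\xi=p_\xi$ almost everywhere.

**Assumption 2.1 (Analytic family).** For each flat $\xi_0$ and each $s\in(1,\infty)$, the following hold for configurations $\xi$ near $\xi_0$.

1. The map $\xi\mapsto q_\xi/q_{\xi_0}$ is the restriction of a real-analytic map into $W^s=\{G:G,\nabla_zG\in L^s(q_{\xi_0})\}$.
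2. The ratios $q_{\xi_0}/q_\xi$ are bounded in $L^s(q_{\xi_0})$.

This assumption is in force throughout. Appendix F verifies it for selection models. The same envelope argument applies to linear and probit regression, spiked covariance models and finite Gaussian location mixtures.

A *loss* is a Borel function $\ell(\theta,\theta',U^TU')\in[0,1]$ that is a pseudometric on $\Theta\times\mathrm{St}(d,k)$ for every $d$. After rescaling, examples are $|\psi(\theta)-\psi(\theta')|$, $\|Ub(\theta)-U'b(\theta')\|$ and $\mathbf 1\{\psi(\theta)\ne\psi(\theta')\}$, for bounded $\psi$ and $b$. For a nonempty class $\Theta'\subset\Theta$, define
$$\mathcal R(n,d)=\inf_{(\hat\theta,\hat U)}\ \sup_{\theta\in\Theta',\,U}\ \mathbb E_{\theta,U}\,\ell(\theta,\hat\theta,U^T\hat U),$$
with estimators valued in $\Theta'\times\mathrm{St}(d,k)$.

## 3. The modulus and the phase diagram

Put $\delta=(d/n)^{1/2}$. Call two configurations $\xi,\xi'$ *$(n,d)$-confusable* if there is $\rho\in[d^{-1/4},1/2]^k$ such that, for $\zeta\in\{\xi,\xi'\}$, all $a\in\mathbb N^k$ and all $j\le k$,
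$$\|q_\zeta-p_\zeta\|_1\le\delta,\tag{3.1}$$
$$\rho^a\|c_{a+e_j}(\zeta)\|_1\le\delta\rho_j,\tag{3.2}$$
$$\rho^a\|c_a(\xi)-c_a(\xi')\|_1\le n^{-1/2}.\tag{3.3}$$
Here $\rho^a=\prod_j\rho_j^{a_j}$. The largest loss over the positions of the two hidden frames is
$$\bar\ell(\xi,\xi')=\sup_{\|K\|_{\rm op}\le1}\ell(\theta,\theta',C^TC'+S^TKS').$$
Define
$$\omega(n,d)=\sup\{\bar\ell(\xi,\xi'):\ \theta,\theta'\in\Theta',\ (\xi,\xi')\text{ is }(n,d)\text{-confusable}\}.$$
The configurations range over a space whose dimension does not depend on $n$ or $d$.

**Theorem 3.1 (Minimax characterization).** Let $d=n^{\alpha+o(1)}$ with $0<\alpha<1$. For every $\varepsilon,A>0$ and all large $n$,
$$\tfrac1{40}\,\omega(n^{1+\varepsilon},d)\ \le\ \mathcal R(n,d)\ \le\ 3\,\omega(n^{1-\varepsilon},d)+n^{-A}.$$
The threshold for $n$ is independent of $\Theta'$ and $\ell$, so both may vary with $n$.

The theorem therefore covers drifting neighborhoods, testing and support recovery.

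One may read $\rho_j$ as the correlation attainable with hidden direction $j$. Condition (3.1) says that the hidden part is too weak to be located. Condition (3.2) says that exploiting the available correlations produces no larger ones. Condition (3.3) says that the two models look alike through those correlations.

Recall that the globally subanalytic sets and functions are those first-order definable from polynomials and analytic functions restricted to compact boxes. All semialgebraic classes and losses qualify.

**Theorem 3.2 (Finite rational phase diagram).** Let $\Theta'$ and $\ell$ be fixed and globally subanalytic. Then one of the following holds.

- For every $\alpha\in(0,1)$, the risk decays faster than every power of $n$.
- There is a continuous function $r:(0,1)\to[0,\infty)$, affine with rational coefficients on each of finitely many intervals, such that
$$\mathcal R(n,d)=n^{-r(\alpha)+o(1)}\qquad\text{whenever }d=n^{\alpha+o(1)}.$$
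Moreover, $r(\alpha)$ is nonincreasing and $r(\alpha)/(1-\alpha)$ is nondecreasing.

## 4. Matching mixtures and observable estimation

In this section $d=n^{\alpha+o(1)}$ and $d'=n^{\alpha'+o(1)}\le d$, where $0<\alpha'\le\alpha<1$. Taking $d'=d$ in Propositions 4.2 and 4.3 gives Theorem 3.1.

### 4.1. Information in a mixture

**Lemma 4.1 (One-observation information bound).** Let $O_1,O_2,\ldots$ be iid given a random element $u$, and let $\mathcal F_N=\sigma(O_1,\ldots,O_N)$. Let $s_i=s(O_i,u)$ be square-integrable random vectors with $\mathbb E[s_i\mid u]=0$. Then
$$\mathbb E\Big|\mathbb E\Big[\sum_{i\le n}s_i\,\Big|\,\mathcal F_n\Big]\Big|^2\le2n\;\mathbb E\big|\mathbb E[s_1\mid\mathcal F_{3n}]\big|^2 .$$

When $s$ is a score, the left side is the Fisher information of the mixture. The lemma needs no assumption on the law of $u$. We apply it first to bound posterior overlaps, and then along a path between the two mixtures.

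**Proposition 4.2 (Lower bound).** For every $\varepsilon>0$ and all large $n$, $\ \mathcal R(n,d)\ge\omega(n^{1+\varepsilon},d')/40$.

### 4.2. A tree estimator

Fix a small $\varepsilon>0$ and put
$$\delta_0=(d/n)^{1/2}\log^3n,\quad\delta_1=(d/n)^{1/2}n^{\varepsilon/3},\quad T=\lceil4/\varepsilon\rceil,\quad D=\lceil5/\min(\varepsilon,\alpha')\rceil.$$
Lemma A.2 supplies finitely many bounded functions $F_i(w,y)$, depending only on the model and $D$. With $\mathrm{He}_l$ the Hermite tensor of order $l$, define
$$A_{i,l}(\xi)=\delta_1^{-1}\int F_i(w,y)\,\mathrm{He}_l(z)\,q_\xi,\qquad1\le l\le D.$$
Consider a tree with at least one edge, degrees at most $D$, and a label $i$ at each vertex. Place $A_{i,l}$ at each vertex with label $i$ and degree $l$, and contract along the edges. The resulting number is the *value* of the tree.

Split the data into $\lceil\log^2n\rceil$ groups, and split each group into $T+2$ blocks of equal size $n_1$. Within each group, proceed as follows.

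1. Compute a Hellinger testing estimator from the first block, and let $V$ be its frame. Write $X_\perp$ for the component of $X$ in $V^\perp$.
2. Average $F_i(V^TX,Y)$ over the second block.
3. Average $\delta_1^{-1}F_i(V^TX,Y)\mathrm{He}_l(X_\perp)$ over each remaining block. Estimate the value of every tree with at most $T$ vertices by using a different block at each vertex.
4. From a fixed countable dense set of configurations with $\theta\in\Theta'$, select the first $\hat\xi$ such that:
   - $\|q_{\hat\xi}-p_{\hat\xi}\|_1<\delta_0$;
   - each $\int F_ip_{\hat\xi}$ differs from its estimate by less than $\delta_1d^{-1/2}$;
   - each tree value differs from its estimate by less than $d^{-1/2}$.

The group reports $(\hat\theta,V\hat C+\hat H\hat S)$ for any frame $\hat H\perp V$, or a default value if no candidate qualifies. The final estimator is the report with the smallest $\ell$-ball containing a majority of all reports.

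**Proposition 4.3 (Upper bound).** For every $A>0$ and all large $n$, this estimator has maximal risk at most $3\,\omega(n^{1-\varepsilon}d'/d,\ d')+n^{-A}$.

Since $\omega$ is nonincreasing in its first argument, the bound on $\mathcal R$ for small $\varepsilon$ implies the bound for every $\varepsilon$.

## 5. Slope rates under Gaussian selection

In both models below, $R$ and the covariates are always observed, and $Y$ is observed when $R=1$. Every coefficient is unknown and has norm at most one. No exclusion restriction or sparsity is imposed.

*Model I (many controls).* Let $X\sim N(0,I_d)$ and $W=\pi^TX+e_0$, and let
$$Y=\beta_0+\beta W+b^TX+\sigma e_1,\qquad R=\mathbf 1\{\gamma_0+\gamma W+g^TX+e_2>0\}.$$
The errors are jointly normal, centered, of unit variance and independent of $X$. The error $e_0$ is independent of $(e_1,e_2)$. We assume $|\mathrm{Corr}(e_1,e_2)|\le1/2$ and $\sigma\in[1,2]$.

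*Model II (many outcomes).* Let $W\sim N(0,1)$, and let
$$Y=\beta_0+\beta W+e_1\in\mathbb R^d,\qquad R=\mathbf 1\{\gamma_0+\gamma W+e_2>0\}.$$
The errors are jointly normal and independent of $W$, with $e_1\sim N(0,I_d)$, $e_2\sim N(0,1)$ and $\|\mathrm{Cov}(e_1,e_2)\|\le1/2$.

**Corollary 5.1 (Selection rates).** Let $d=n^{\alpha+o(1)}$ with $0<\alpha<1$. Up to factors $n^{o(1)}$, the minimax errors are as follows.

| | Target | Minimax error | Change of regime |
|---|---|---|---|
| (i) | $\beta$ in Model I | $n^{-1/3}$ | none |
| (ii) | $\lVert b\rVert$ in Model I with $\pi=0$, $\beta=\gamma=0$ | $n^{-1/3}+d^{1/4}n^{-1/2}$ | $\alpha=2/3$ |
| (iii) | $\beta$ in Model II, Euclidean loss | $n^{-1/3}+(d/n)^{3/8}$ | $\alpha=1/9$ |

Rates (i) and (ii) are unchanged if $\sigma$ is known. In Model I, uniformly consistent discrimination between $\beta=0$ and $|\beta|\ge n^{-c}$ is possible for $c<1/3$ and impossible for $c>1/3$.

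**Remark 5.2 (Known scale in fixed dimension).** The pair used for (i) also answers the known-scale question in Song (2026, Remark G.5). In that paper's notation, its Lemma D.1 bounds Hellinger distance by a constant times the change in
$$\big(\gamma,\ \beta_0+a\lambda(t_0),\ \beta_s-ah(t_0)g,\ \sigma^2-a^2h(t_0),\ a^3,\ agg^T,\ a^2g\big).$$
Keep $\sigma$ fixed and take $g=(\tau,0,\ldots,0)$, $a=\pm\tau$, $\beta_0=-a\lambda(t_0)$ and $\beta_s=h(t_0)(a+\tau)g$. The distance is $O(\tau^3)$, while the first slopes are $0$ and $2h(t_0)\tau^2$. The two-point arguments there then give the same $n^{-1/3}$ rate and support boundary as for free scale.

## 6. Discussion

Theorem 3.1 reduces a high-dimensional minimax problem to inequalities among finite-dimensional configurations. It determines exponents, but not logarithmic factors or constants. The number of indices is fixed, the coordinates outside the index space are standard Gaussian, and $d$ is polynomially smaller than $n$. The pilot searches an exponentially large net, so we make no claim about efficient computation.

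## Appendix A. Norm comparisons for analytic families

Constants implicit in $\lesssim$ never depend on $n$, $d$ or the configurations.

Any frame $U'$ can be written as $UC+HS$ with $\|C-I\|+\|S\|\lesssim\|U-U'\|$. Assumption 2.1 at the flat configurations $(\theta,I,0)$ therefore gives
$$\|P_{\theta,U}-P_{\theta',U'}\|_1\lesssim|\theta-\theta'|+\|U-U'\|.\tag{A.1}$$
In particular, $\xi\mapsto q_\xi$ is $L^1$-continuous, and the flat configurations form a compact set $\Xi_0$.

**Lemma A.1.** Let $G$ be a real-analytic map from a neighborhood of $x_0\in\mathbb R^p$ into a Banach space $B$. There are finitely many $\varphi_i\in B^*$ with $\|G(x)\|\lesssim\sum_i|\varphi_i(G(x))|$ near $x_0$. If $B$ is reflexive, they can be chosen from any subset $\Gamma\subset B^*$ that separates points.

*Proof.* The ring of convergent power series is Noetherian. Hence finitely many germs $\varphi_i\circ G$ generate the ideal generated by all germs $\varphi\circ G$. The closed, convex, symmetric sets
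$$\Big\{\varphi:\ |\varphi(G(x))|\le N\sum_i|\varphi_i(G(x))|\ \text{ for }|x-x_0|\le1/N\Big\}$$
thus cover $B^*$. By Baire's theorem, one of them contains a ball about the origin. Taking the supremum over that ball proves the first claim.

It follows that the weak closure of $\{G(x)/\|G(x)\|:x\text{ near }x_0,\ G(x)\ne0\}$ omits zero. If $B$ is reflexive, this closure is weakly compact. Finitely many sets $\{|\varphi|>c\}$, with $\varphi\in\Gamma$ and $c>0$, therefore cover it. ∎

**Lemma A.2.** Fix $D$ and $s\ge2$. There are finitely many bounded functions $F_i(w,y)$ with the following property. Suppose that $\|q_\xi-p_\xi\|_1$ and $\|q_{\xi'}-p_{\xi'}\|_1$ are sufficiently small, and let $g\in\mathrm{span}\{c_a(\xi),c_a(\xi'):|a|\le D\}$. Then
$$\|g\|_1\lesssim\sum_i\Big|\int F_ig\Big|.\tag{A.2}$$
If $\|p_\xi-p_{\xi'}\|_1$ is also sufficiently small, then $p=p_\xi$ and $f=q_{\xi'}/p-1$ satisfy
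$$\|g/p\|_{L^2(p)}\lesssim\|g\|_1,\qquad\|f\|_{L^s(p\otimes\nu_k)}+\|\nabla_zf\|_{L^s(p\otimes\nu_k)}\lesssim\|q_{\xi'}-p\|_1.\tag{A.3}$$

*Proof.* By compactness and homogeneity, it suffices to work near a flat pair with marginals $p_0,p_0'$, and near a unit vector of coefficients for $g$.

The function $g$ depends analytically on the pair and the coefficients, in the Hilbert space with squared norm $\int g^2/(p_0+p_0')$. This norm dominates a multiple of $\|g\|_1$, and bounded functions separate points. Lemma A.1 gives (A.2).

For (A.3) we may assume $p_0=p_0'$. Apply Lemma A.1, with bounded test functions, to $g/p_0$ in $L^4(p_0)$ and to $(q_{\xi'}-p_\xi)/p_0$ in the reflexive space $W^{2s}$. Each norm is then bounded by a multiple of the corresponding $L^1$ norm. Finally,
$$\int|G/p|^sp\le\|G/p_0\|_{L^{2s}(p_0)}^s\,\|(p_0/p)^{s-1}\|_{L^2(p_0)}.$$
The last factor is bounded by Jensen's inequality and Assumption 2.1. ∎

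Taking $\xi'=\xi$ and using Cauchy–Schwarz gives
$$\sup_{a\ne0}\|c_a(\xi)\|_1\le\|f\|_{L^2(p\otimes\nu_k)}\lesssim\|q_\xi-p_\xi\|_1.\tag{A.4}$$

## Appendix B. Proof of the information inequality

*Proof of Lemma 4.1.* Put $S=\sum_{i\le n}s_i$, $I_N=\mathbb E|\mathbb E[S\mid\mathcal F_N]|^2$ and $v=\mathbb E|\mathbb E[s_1\mid\mathcal F_{3n}]|^2$. If $v=0$ then $I_n=0$, so assume $v>0$.

For $n<N\le3n$, let $b_N=\mathbb E\langle\mathbb E[s_1\mid\mathcal F_N],\mathbb E[s_2\mid\mathcal F_N]\rangle$. Exchangeability and Jensen's inequality give $I_N\le nv+n(n-1)b_N$. Since $\mathbb E[s_N\mid\mathcal F_{N-1}]=0$, exchangeability also gives
$$nb_N=\mathbb E\big\langle\mathbb E[s_N\mid\mathcal F_N],\ \mathbb E[S\mid\mathcal F_N]-\mathbb E[S\mid\mathcal F_{N-1}]\big\rangle\le\{v(I_N-I_{N-1})\}^{1/2}.$$

Suppose that $I_n>2nv$. The sequence $I_N$ is nondecreasing, so $I_N/2<n\{v(I_N-I_{N-1})\}^{1/2}$. Hence
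$$\frac1{I_{N-1}}-\frac1{I_N}\ge\frac{I_N-I_{N-1}}{I_N^2}>\frac1{4n^2v}.$$
Summing over the $2n$ values of $N$ yields $1/I_n>1/(2nv)$, a contradiction. ∎

We use the following consequence. Suppose $O_i$ has conditional density $1+f(o,u)\ge1/2$ relative to a law $P_*$, and $\int g(o,u)P_*(do)=0$. Then
$$\mathbb E\Big|\mathbb E\Big[\sum_{i\le n}\frac{g(O_i,u)}{1+f(O_i,u)}\,\Big|\,\mathcal F_n\Big]\Big|^2\le4n\,\mathbb E\int\big|\mathbb E[g(o,u)\mid\mathcal F_{3n}]\big|^2P_*(do).\tag{B.1}$$
Indeed, by Bayes' formula, $\mathbb E[s_{3n}\mid\mathcal F_{3n}]$ is the ratio $\mathbb E[g(o,u)\mid\mathcal F_{3n-1}]/\mathbb E[1+f(o,u)\mid\mathcal F_{3n-1}]$ at $o=O_{3n}$. The denominator is the conditional density of $O_{3n}$ and is at least $1/2$. Jensen's inequality then replaces $3n-1$ by $3n$.

## Appendix C. Indistinguishable mixtures

*Proof of Proposition 4.2.* Let $(\xi,\xi')$ be $(n^{1+\varepsilon},d')$-confusable with weights $\rho$. Put
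$$\delta^2=d'/n^{1+\varepsilon},\qquad m=\lfloor d'/k\rfloor-1,\qquad\kappa=n^{-\varepsilon}+1/m.$$
Both $\delta$ and $\kappa$ are polynomially small in $n$.

Let $V$ consist of the first $k$ coordinate vectors. Choose $k$ further disjoint blocks of $m$ coordinates. Let the columns $u_1,\ldots,u_k$ of $H$ be independent and uniform on the unit spheres of these blocks. Under $P_*$, let $(w,y)$ have density $p=p_\xi$, with all other coordinates independent standard normal.

**Truncation.** Given $u$, the two laws have densities $1+f$ relative to $P_*$, where $f=q_\xi/p-1$ or $f=q_{\xi'}/p-1$. Take a smooth function $\chi$ with $\chi(x)=x$ on $[-1/8,1/8]$, $|\chi|\le1/4$ and $|\chi'|\le1$. Replace each $f$ by $\chi(f)-\mathbb E_*\chi(f)$, and call the results $f_0$ and $f_1$.

By (A.3), $P_*(|f|>1/8)\lesssim\delta^s$ for every $s$. Hölder's inequality shows that the replacement changes $f$ and $\nabla_zf$ in $L^2(P_*)$ by less than any power of $n$. It therefore changes the sample laws by $o(1)$ in total variation.

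For $x\in[0,1]$, write
$$f_x=(1-x)f_0+xf_1=\sum_at_a(w,y)h_a(z),\qquad f_1-f_0=\sum_a\dot t_a(w,y)h_a(z).$$
Then $|f_x|\le1/2$. By (3.1)–(3.3) and (A.3), the $L^2(p)$ norms satisfy
$$\sum_b|b|\,\|t_b\|^2\lesssim\frac{\kappa m}n,\qquad\rho^{2a}\|t_{a+e_j}\|^2\lesssim\frac mn\rho_j^2,\qquad\rho^{2a}\|\dot t_a\|^2\lesssim\frac\kappa n.\tag{C.1}$$
Constants here and below may depend on fixed multi-indices, but not on $x$.

**A recursion for overlaps.** Sample from $1+f_x$. Let $u,\tilde u$ be two independent posterior draws given $N$ observations, and write $\mathbb E_N$ for the joint expectation. Put $Q_j=\langle u_j,\tilde u_j\rangle$ and $u^{\otimes a}=\bigotimes_ju_j^{\otimes a_j}$. Define
$$M_a(N)=\mathbb E_NQ^a=\mathbb E\big|\mathbb E[u^{\otimes a}\mid\mathcal F_N]\big|^2\in[0,1].$$

Let $\nabla_j$ be the spherical gradient in $u_j$, and $\partial_j$ the Euclidean gradient. On the sphere, $\int\nabla_j\varphi=(m-1)\int u_j\otimes\varphi$. Also $\nabla_ju^{\otimes a}=\partial_ju^{\otimes a}-a_ju_j\otimes u^{\otimes a}$. Applying these identities to $u^{\otimes a}$ times the likelihood gives
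$$(m-1+a_j)\,\mathbb E[u_j\otimes u^{\otimes a}\mid\mathcal F_N]=\mathbb E[\partial_ju^{\otimes a}\mid\mathcal F_N]+\mathbb E\Big[\sum_{i\le N}\frac{\nabla_jf_x(O_i,u)\otimes u^{\otimes a}}{1+f_x(O_i,u)}\,\Big|\,\mathcal F_N\Big].$$
The tensor $\partial_ju^{\otimes a}$ is a sum of $a_j$ rearrangements of $I_m\otimes u^{\otimes(a-e_j)}$. The first term on the right thus has second moment at most $a_j^2mM_{a-e_j}(N)$.

The function $\nabla_jf_x$ is $P_*$-centered, because the part of block $j$ orthogonal to $u_j$ is centered and independent of $(w,z,y)$. Hence (B.1) applies to the second term.

To evaluate it, note that $\int f_x(o,u)f_x(o,\tilde u)\,dP_*=\sum_b\|t_b\|^2Q^b$. The Hermite series converges in the Gaussian Sobolev norm, so we may differentiate termwise on both spheres. For $Q_j^l$, the trace of the mixed derivative is
$$lQ_j^{l-1}(m-2+Q_j^2)+l(l-1)Q_j^{l-2}(Q_j^3-Q_j).$$
Consequently
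$$K_j(Q):=\int\langle\nabla_jf_x(o,u),\nabla_jf_x(o,\tilde u)\rangle\,dP_*=\sum_b\|t_b\|^2\,b_j\,Q^{b-e_j}\{m-1-b_j(1-Q_j^2)\},$$
and
$$M_{a+e_j}(N)\lesssim\frac{a_j}mM_{a-e_j}(N)+\frac N{m^2}\,\mathbb E_{3N}\big[Q^aK_j(Q)\big].\tag{C.2}$$
The quantity $l(1-Q_j^2)|Q_j|^{(l-1)/2}$ is bounded uniformly in $l\ge1$. Thus the term of $K_j$ indexed by $b$ has absolute value at most
$$C\,m\,b_j\|t_b\|^2\,|Q|_\infty^{(|b|-1)/2},\tag{C.3}$$
where $C$ is an absolute constant.

**Solving the recursion.** From now on, $N$ is any fixed multiple of $n$. By (C.1) and (C.3), $N|K_j|/m^2\lesssim\kappa$. Taking $a=(2i-1)e_j$ in (C.2) gives $M_{2ie_j}(N)\lesssim\kappa M_{(2i-2)e_j}(3N)$. Therefore
$$\mathbb E_N|Q|_\infty^{2i}\lesssim\kappa^i\qquad\text{for every }i.\tag{C.4}$$

We claim the finer bound
$$M_a(N)\lesssim\rho^{2a}+\kappa^i\qquad\text{for every }a\text{ and }i.\tag{C.5}$$
It is trivial for $i=0$ and for $a=0$. Assume it for $i$, for all $a$ and all fixed multiples $N$. We prove it for $i+1$ by induction on $|a|$, bounding three parts of (C.2).

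- The first term is $\lesssim\rho^{2(a+e_j)}+\kappa^{i+1}$, by the inner induction and $1/m\lesssim\rho_j^4$.
- The terms of $K_j$ with $|b|>4i+1$ contribute $O(\kappa^{i+1})$ in total, by (C.1), (C.3) and (C.4).
- Each of the finitely many remaining terms has $b_j\ge1$. By the outer induction and (C.1), it contributes at most a constant times
$$\frac nm\|t_b\|^2\{M_{a+b-e_j}(3N)+M_{a+b+e_j}(3N)\}\lesssim\frac nm\|t_b\|^2\{\rho^{2(a+b-e_j)}+\kappa^i\}\lesssim\rho^{2(a+e_j)}+\kappa^{i+1}.$$

This proves (C.5).

**Total variation.** The score in $x$ of the $n$-sample mixture is the conditional expectation in (B.1), with $g=f_1-f_0$. Its Fisher information therefore satisfies
$$I(x)\le4n\sum_a\|\dot t_a\|^2M_a(3n).$$
Use (C.1) and (C.5) for $|a|<2i$, and (C.4) for $|a|\ge2i$. Since $\sum_a\|\dot t_a\|^2\le1$, we obtain $I(x)\lesssim\kappa+n\kappa^i$. This is $o(1)$ for a large fixed $i$. The two mixtures thus have total variation distance at most $\frac12\int_0^1\sqrt{I(x)}\,dx=o(1)$.

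**From mixtures to risk.** Put $\Delta=\bar\ell(\xi,\xi')$. Let $\mathcal A=\{(\theta,VC+HS):H\perp V\}$, and define $\mathcal A'$ likewise. If both sets have $\ell$-diameter at most $\Delta/4$, they are separated by at least $\Delta/2$. The testing bound then gives $\mathcal R\ge(1-o(1))\Delta/8$.

Otherwise one set, say $\mathcal A$, has diameter greater than $\Delta/4$. The distance between two of its points is a function $e(K)$ of $K=H^T\tilde H$. Any two hidden frames are orthogonal to a common third frame, so $\mathrm{diam}\,\mathcal A\le2e(0)$.

Let $\|K\|_{\rm op}\le1/2$, and take mutually orthogonal hidden frames $H_1,H_2,H_3$. The frame $(H_1+H_2)K+H_3(I-2K^TK)^{1/2}$ has overlap $K$ with both $H_1$ and $H_2$. Hence $e(0)\le2e(K)$, and $e(K)\ge\Delta/16$.

By (C.4), two posterior draws are at distance at least $\Delta/16$ with probability $1-o(1)$. The triangle inequality gives Bayes risk at least $(1-o(1))\Delta/32$ for the loss $\min(\ell,\Delta)$. Undoing the truncation costs $o(\Delta)$. All errors are uniform over confusable pairs, which proves the proposition. ∎

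## Appendix D. Tree values and alignment

Tensor norms in Appendices D and E are Frobenius norms.

**Lemma D.1.** Let $(A_\iota)$ and $(A'_\iota)$ be finite families of symmetric tensors on $\mathbb R^k$, with matching positive orders and norms at most $\eta\le1$. Let $\eta^T\le\tau\le1$. Suppose their values differ by at most $2\tau$ on all trees with at most $T$ vertices.

After an orthogonal change of coordinates for each family, there are weights with $\sqrt\tau\le\rho_j\lesssim\eta+\sqrt\tau$ such that all corresponding entries satisfy
$$\big(|A_{j_1\ldots j_l}|+|A'_{j_1\ldots j_l}|\big)\rho_{j_1}\cdots\rho_{j_{l-1}}\lesssim\rho_{j_l},\qquad|(A-A')_{j_1\ldots j_l}|\,\rho_{j_1}\cdots\rho_{j_l}\lesssim\tau.$$
The constants depend only on $k$, $T$, and the number and orders of the tensors.

*Proof.* For a rooted tree $t$ with root tensor $A$ and subtrees $t_1,\ldots,t_{l-1}$, define recursively $v_t=A[v_{t_1},\ldots,v_{t_{l-1}},\cdot\,]\in\mathbb R^k$. Define $v_t'$ in the same way. Trees with more than $T$ vertices have values and vectors of size at most $\tau$. Hence all tree values agree within $2\tau$.

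Let $B$ and $B'$ have columns $v_t$ and $v_t'$, for trees with at most $T$ vertices. Inner products of columns are tree values, so $\|B^TB-B'^TB'\|\lesssim\tau$. Rotate the primed family so that $BB'^T$ is symmetric and positive semidefinite. Put $Z_\pm=B\pm B'$. Then $Z_-Z_+^T$ is symmetric, and
$$2\|B^TB-B'^TB'\|^2=\|Z_+^TZ_-\|^2+\|Z_-Z_+^T\|^2,\qquad Z_+Z_+^T\succeq BB^T+B'B'^T\succeq Z_-Z_-^T.$$
It follows that $\|B^TZ_-\|+\|Z_-^TZ_-\|\lesssim\tau$.

Rotate both families together so that $BB^T+\tau I=\mathrm{diag}(\rho_j^2)$. Let $E$ be the ellipsoid with semiaxes $\rho_je_j$. The preceding bounds give, for every rooted tree $t$,
$$|v_t-v_t'|\lesssim\sqrt\tau,\qquad\sup_{x\in E}|\langle x,v_t-v_t'\rangle|\lesssim\tau.\tag{D.1}$$

The set $E$ is the image of a unit ball under the matrix $[B,\sqrt\tau I]$. Call the columns of this matrix generators. Every $v_t$, every $v_t'$ and every vector of length $O(\sqrt\tau)$ lies in a constant multiple of $E$.

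Insert $l-1$ generators into $A$ and $A'$. If all of them are tree vectors, the results are $v_t$ and $v_t'+O(\sqrt\tau)$ for some $t$. Otherwise both results are $O(\sqrt\tau)$. By multilinearity, for $x_1,\ldots,x_{l-1}\in E$,
$$A[x_1,\ldots,x_{l-1},\cdot\,],\ A'[x_1,\ldots,x_{l-1},\cdot\,]\in CE,\qquad|(A-A')[x_1,\ldots,x_{l-1},\cdot\,]|\lesssim\sqrt\tau.\tag{D.2}$$
Taking the $x_i$ to be semiaxes proves the first assertion.

Now insert $l$ generators into $A-A'$. If one of them is $\sqrt\tau e_j$, the result is $O(\tau)$ by (D.2). If all are tree vectors, then $A[v_{t_1},\ldots,v_{t_l}]-A'[v'_{t_1},\ldots,v'_{t_l}]$ is a difference of tree values, hence $O(\tau)$. Replacing the $v'_{t_i}$ by $v_{t_i}$ one at a time costs $O(\tau)$, by (D.1) and (D.2). Thus $A-A'$ is $O(\tau)$ on $E^l$, which proves the second assertion. ∎

## Appendix E. Proofs of the risk bound and the phase diagram

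*Proof of Proposition 4.3.* Consider one group.

**The pilot.** We use the Le Cam–Birgé theorem (Birgé, 2006) in the following form. Suppose a model has a Hellinger $\eta$-net with at most $\exp(n_1\eta^2)$ points, and $n_1\eta^2\to\infty$. Then a net-valued estimator has Hellinger error $O(\eta)$ with probability tending uniformly to one.

By (A.1), this applies with $\eta^2\asymp d\log n/n_1$. Gaussian averaging over $V^\perp$ is an $L^1$ contraction that fixes the pilot density. Hence the true configuration $\xi$ relative to $V$ satisfies $\|q_\xi-p_\xi\|_1<\delta_0$ with probability $1-o(1)$. Condition on such a pilot. By (A.4), every configuration satisfying this inequality has $\|A_{i,l}\|\le n^{-\varepsilon/4}$ for large $n$.

**The tree estimates.** Each tensor average has mean $H^{\otimes l}A_{i,l}(\xi)$, and the isometry $H$ preserves tree values. By (A.3), Cauchy–Schwarz and Gaussian hypercontractivity, $\mathbb E\langle B,\mathrm{He}_l(X_\perp)\rangle^2\lesssim\|B\|^2$ for every tensor $B$. Thus each average has covariance operator at most $\varsigma^2I$, where
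$$\varsigma^2\lesssim(n_1\delta_1^2)^{-1}=o(1/d).$$

Expand a tree estimate according to the set of vertices at which the centered error replaces the mean. Suppose this set has $s\ge1$ vertices. The corresponding term pairs the tensor product of $s$ independent errors with a deterministic tensor.

That tensor is a product of contractions of means, each of norm at most one, and one identity matrix for each edge inside the set. There are at most $s-1$ such edges. The term therefore has second moment at most $\varsigma^{2s}d^{s-1}=o(1/d)$.

The averages of $F_i$ have variance $O(1/n_1)=o(\delta_1^2/d)$. So, with probability $1-o(1)$, the true configuration satisfies all inequalities in step 4. They are strict and involve continuous functions, so some member $\hat\xi$ of the dense set satisfies them too.

**Confusability.** Apply Lemma D.1 to $\xi$ and $\hat\xi$, with $\eta=n^{-\varepsilon/4}$ and $\tau=d'^{-1/2}$. Rotating the hidden coordinates replaces $S$ by $OS$ for an orthogonal $O$, and leaves $\bar\ell$ unchanged.

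For large $n$, the weights satisfy $d'^{-1/4}\le\rho_j\le n^{-1/D}$. The entries of $A_{i,|a|}$ are $\sqrt{a!}\,\delta_1^{-1}\int F_ic_a$. Hence (A.2) gives, for $\zeta\in\{\xi,\hat\xi\}$ and all coefficients of order between $1$ and $D$,
$$\rho^a\|c_{a+e_j}(\zeta)\|_1\lesssim\delta_1\rho_j,\qquad\rho^a\|c_a(\xi)-c_a(\hat\xi)\|_1\lesssim\delta_1\tau.$$
For $a=0$, the second bound follows from the constraint on $\int F_ip_{\hat\xi}$. For $|a|\ge D$, both follow from (A.4) and $\rho^a\le1/n$.

With $n'=n^{1-\varepsilon}d'/d$, we have $(d'/n')^{1/2}=n^{\varepsilon/6}\delta_1$ and $n'^{-1/2}=n^{\varepsilon/6}\delta_1\tau$. The pair is therefore $(n',d')$-confusable for large $n$. The report then has loss at most $\omega(n',d')$.

By Hoeffding's inequality, a majority of the groups succeed except with probability $\exp(-c\log^2n)$. On that event, the final estimator has loss at most $3\omega(n',d')$. ∎

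*Proof of Theorem 3.2.* The map
$$(\xi,\xi',\rho)\mapsto\big(\rho^a\{c_a(\xi)-c_a(\xi')\}\big)_a$$
is analytic into $\ell^\infty(L^1)$ near each point of the compact set $\Xi_0^2\times[0,1/2]^k$. By Lemma A.1, its norm is locally comparable to a finite sum of absolute values of analytic functions. The same holds for the norms in (3.1) and (3.2). A finite cover therefore yields a globally subanalytic function $\tilde\omega$ of $(1/n,1/d)$ such that
$$\omega(Cn,d)\le\tilde\omega\le\omega(n/C,d)\qquad\text{when }d/n\text{ is small}.$$

We use the preparation theorem (Parusiński, 1994; Lion and Rolin, 1997). The domain of a globally subanalytic function of $(x,y)$ splits into finitely many cells. On each cell, the function vanishes or is comparable in absolute value to $|A(x)||y-B(x)|^q$, with $q$ rational. Here $A$, $B$ and the cell walls are globally subanalytic. Each is thus eventually zero or asymptotic to a multiple of a rational power as $x\downarrow0$.

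Consequently, for $\beta\in(0,1)$ outside a finite set of rationals,
$$\omega(n,n^{\beta+o(1)})=n^{-\varphi(\beta)+o(1)}.$$
On each complementary interval, $\varphi$ is affine with rational coefficients, or is infinite because $\omega$ vanishes.

Fix $\alpha$, take $\alpha'<\alpha$, and put $u=1-\varepsilon-\alpha+\alpha'$. For generic choices, Propositions 4.2 and 4.3 give
$$u\,\varphi(\alpha'/u)\le\liminf\frac{-\log\mathcal R}{\log n}\le\limsup\frac{-\log\mathcal R}{\log n}\le(1+\varepsilon)\,\varphi\Big(\frac{\alpha'}{1+\varepsilon}\Big).$$
For small $\varepsilon$, both arguments of $\varphi$ are less than $\alpha$. Let $\varepsilon\downarrow0$ and then $\alpha'\uparrow\alpha$. The exponent therefore exists and equals the left limit $r(\alpha)=\varphi(\alpha-)$.

Now keep $\alpha'$ fixed and let $\varepsilon\downarrow0$. The number $\beta=\alpha'/(1-\alpha+\alpha')$ ranges over $(0,\alpha)$ as $\alpha'$ does, and $1-\alpha+\alpha'=(1-\alpha)/(1-\beta)$. Using left continuity at the exceptional points, we obtain
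$$\frac{1-\alpha}{1-\beta}\,r(\beta)\le r(\alpha)\le r(\beta),\qquad0<\beta<\alpha<1.$$
Thus $r$ is either identically infinite, or finite and continuous with the stated monotonicity. ∎

## Appendix F. The selection models

Let $(G,L)$ be jointly Gaussian in a fixed dimension, where $G=(G_c,G_o)$ lists covariates and outcomes. Write $\mathbb EG=m$, $\mathrm{Cov}\,G=\Sigma$, $\mathbb EL=t$, $\mathrm{Var}\,L=1$ and $\mathrm{Cov}(G,L)=v$. The parameters range over a compact set on which the joint covariance is nonsingular. We observe $G_c$ and $R=\mathbf 1\{L>0\}$, and we observe $G_o$ when $R=1$.

Put $\lambda=\phi/\Phi$ and $h=-\lambda'$. We use the facts $0<h<1$ and $\lambda''>0$ (Song, 2026, Lemma A.1).

**Analyticity.** On each branch, the observed density is a Gaussian density times $\Phi$ of an affine function. For real $u$, complex $\zeta$ and standard normal $Z$,
$$\Big|\frac{\Phi(u+\zeta)}{\Phi(u)}\Big|=\big|\mathbb E[e^{-\zeta Z-\zeta^2/2}\mid Z<u]\big|\le Ce^{C(|\zeta||u|+|\zeta|^2)}.$$
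Fix $\eta>0$. On a small complex neighborhood of any parameter, the density ratio and its gradient are therefore holomorphic and bounded by $Ce^{\eta|o|^2}$ at the observation $o$. The reciprocal ratio has the same bound for real parameters. The observed law is sub-Gaussian, so dominated convergence gives analyticity in any prescribed $L^s$.

Model I is an index model with $k=3$, whose index space contains $\pi$, $b$ and $g$. For Model II, let $X=Y$ when $R=1$, and let $X$ be independent standard normal noise otherwise. This is an equivalent index model with $k=3$ and label $(W,R)$. In both cases Assumption 2.1 follows.

**Lemma F.1.** With $\Delta$ denoting a difference between two parameter values,
$$\|P-P'\|_1\asymp|\Delta m_c|+|\Delta\Sigma_{cc}|+|\Delta t|+|\Delta(m+\lambda(t)v)|+|\Delta(\Sigma-h(t)vv^T)|+|\Delta v|(|v|+|v'|)^2.$$

These are multivariate versions of the coordinates in Song (2026, Section 4.1).

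*Proof.* Work near a pair of densities $\pi_0,\pi_0'$, in the Hilbert space with squared norm $\int g^2/(\pi_0+\pi_0')$. By Lemma A.1, this norm is equivalent to the $L^1$ norm on the differences $P-P'$.

The functions $Re^{s^TG}$ and $e^{s^TG_c}$, for $|s|\le1$, define bounded functionals that separate points. By Lemma A.1 again, finitely many of them control $\|P-P'\|_1$. Now
$$\log\mathbb E[Re^{s^TG}]=\log\Phi(t)+s^T(m+\lambda v)+\tfrac12s^T(\Sigma-hvv^T)s+J(t,s^Tv),$$
where $J$ is smooth and $|\partial_xJ(t,x)|\lesssim x^2$. This proves the upper bound.

Conversely, the covariate moments, $t$, and the first three respondent cumulants are Lipschitz functions of finitely many observed moments. Each such moment is a bounded functional. The cumulants are $m+\lambda v$, $\Sigma-hvv^T$ and $\lambda''(t)v^{\otimes3}$. Finally, $|\Delta(v^{\otimes3})|\asymp|\Delta v|(|v|+|v'|)^2$, because $v\mapsto v^{\otimes3}$ is homogeneous, injective, and an immersion away from zero. ∎

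If $\|P-P'\|_1\lesssim\eta\le1$, the lemma gives $|\Delta v_c|\lesssim\eta$ and
$$\Delta\Sigma_{oc}=h(t)\,\Delta v_o\,v_c^T+O(\eta),\qquad|\Delta v_o|(|\Delta v_o|+|v_c|)^2\lesssim\eta,\qquad|\Delta\Sigma_{oc}|\lesssim\eta^{2/3}.\tag{F.1}$$
The last bound follows from the first two, since $|\Delta v_o||v_c|=(|\Delta v_o|^3)^{1/6}(|\Delta v_o||v_c|^2)^{1/2}$.

*Proof of Corollary 5.1.* By Theorem 3.1, it suffices to compute $\omega(n,d)$ up to constants when $\delta=(d/n)^{1/2}$ is small.

**A common lower bound.** Use one visible standard normal covariate and one visible outcome, with $t=0$, $v_c=\tau$ and $v_o=\pm\tau$. Give the outcome mean $-\lambda(0)v_o$, slope $h(0)\tau(v_o+\tau)$ and a fixed residual variance. By Lemma F.1, the two laws are $O(\tau^3)$ apart. Their slopes are $0$ and $2h(0)\tau^2$. Both configurations are flat, so they are confusable when $\tau\le cn^{-1/6}$. Thus $\omega\gtrsim n^{-1/3}$ in all three cases, even with known scale.

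**Consequences of confusability in Model I.** Let $x_j$, $y_j$ and $v_j$ be the covariances of $z_j$ with $W$, $Y$ and $L$. Gaussian integration by parts gives
$$\mathbb E[z_jW]=x_j,\qquad\mathbb E[z_jR]=\phi(t)v_j,\qquad\mathbb E[z_jRY]=\Phi(t)y_j+O(|v_j|).$$
These are integrals against $c_{e_j}$. Hence (3.2) and (A.3) give, at both endpoints,
$$|x_j|+|y_j|+|v_j|\lesssim\delta\rho_j.\tag{F.2}$$

Set $w_j'=\rho_jz_j/2+(1-\rho_j^2/4)^{1/2}Z_j$, with independent standard normal $Z_j$. The density of $(w,w',y)$ is $\sum_a(\rho/2)^ac_ah_a(w')$. By (3.3), the two such densities are within $2^kn^{-1/2}$ in $L^1$. They are selected Gaussian laws with covariates $(w,w',W)$, so (F.1) applies with $\eta=n^{-1/2}$.

**Case (i).** We have
$$\beta=\mathrm{Cov}(Y,W)-\mathrm{Cov}(w,Y)^T\mathrm{Cov}(w,W)-\sum_jx_jy_j.$$
By (F.1), the first two terms differ between the endpoints by $O(n^{-1/3})$, and $\rho_j(|\Delta x_j|+|\Delta y_j|)\lesssim n^{-1/3}$. Together with (F.2), this gives $|\Delta\beta|\lesssim n^{-1/3}$.

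The discrimination statement follows by applying Theorem 3.1 to the support loss on $\{\beta=0\text{ or }|\beta|\ge n^{-c}\}$. For small $\varepsilon$, the modulus in the upper bound is zero if $c<1/3$. The modulus in the lower bound is one if $c>1/3$.

**Case (ii).** The visible parts of $b$ differ by $O(n^{-1/3})$, and its hidden coordinates are the $y_j$. From (F.1),
$$\rho_j|\Delta y_j|\lesssim n^{-1/2}+|\Delta v_o|\rho_j|v_j|,\qquad|\Delta v_o|^2\rho_j|v_j|\lesssim n^{-1/2}.$$
Multiply the first inequality by $|\Delta y_j|/\rho_j$, and use (F.2) and Young's inequality. This gives
$$|\Delta y_j|^2\lesssim\delta n^{-1/2}+|\Delta v_o|^2v_j^2\lesssim\delta n^{-1/2}=\sqrt d/n,$$
which proves the upper bound.

For the lower bound, compare $b=0$ with a hidden $b$ of norm $\tau=cd^{1/4}n^{-1/2}$. Fix $\sigma$, and set all other coefficients and the correlation to zero. By (A.1) and (A.4), $\|c_a\|_1\lesssim\tau$ for $a\ne0$, while $\|\Delta c_0\|_1\lesssim\tau^2$. For small $c$, the pair is confusable with $\rho_j=d^{-1/4}$.

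**Case (iii).** Here $p_\xi$ is the density of the model whose vector parameters are projected onto $V$. By (3.3) at $a=0$ and (F.1), the visible slopes differ by $O(n^{-1/3})$.

Let $\beta_\perp$ and $v_\perp$ be the hidden parts of $\beta$ and $v_o$. Lemma F.1 applied to (3.1) gives
$$|\beta_\perp-hv_cv_\perp|+|\beta_\perp\beta_\perp^T-hv_\perp v_\perp^T|+v_c^2|v_\perp|\lesssim\delta.$$
Taking a trace yields $h(1-hv_c^2)|v_\perp|^2\lesssim\delta$, so $|v_\perp|\lesssim\delta^{1/2}$. Hence
$$|\beta_\perp|\lesssim\delta+(v_c^2|v_\perp|)^{1/2}|v_\perp|^{1/2}\lesssim\delta^{3/4}.$$

Conversely, take $t=0$, $v_c=\tau$ and a hidden $v_o$ of norm $\tau^2$. Set $\beta_0=-\lambda(0)v_o$ and $\beta=h(0)\tau v_o$. Lemma F.1 gives $\|q_\xi-p_\xi\|_1\lesssim\tau^4$. For $\tau^4=c\delta$, (A.4) shows that $(\xi,\xi)$ is confusable with $\rho_j=1/2$. Reversing the hidden frame changes $\beta$ by $2h(0)\tau^3\asymp(d/n)^{3/8}$. ∎
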